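\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fR}{\mathfrak R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
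\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Minimal degree for a given $p$-class tower]{Minimal Degree of Number Fields with a Given $p$-Class Tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $G$ a finite $p$-group with $d$ generators, $r$ relations and $p$-class $c$. If $G$ is the Galois group of the $p$-class field tower of a number field of degree $n$, then $r-d<n$ by a theorem of Shafarevich. We prove the converse for every power $n$ of $p$ that exceeds a linear function of $d$ and $c$. Hence every $G$ occurs in degree $O_p(\log^2|G|)$, and this order of magnitude is best possible. The earlier bounds, due to Hajir, Maire and Ramakrishna and to Kim, have size $|G|$ in general.
\end{abstract}

\maketitle

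\section{Introduction}

For a number field $F$ and a prime $p$, let $\cT_F$ be the Galois group of the maximal unramified pro-$p$ extension of $F$. A basic problem is to decide which groups occur as $\cT_F$. Ozaki \cite{Oz} proved that every finite $p$-group does, if the degree of $F$ is unrestricted. This paper is concerned with the groups that occur in a given degree, and in particular with the size of
\[
\tau_p(G)=\min\{[F:\Q] : \cT_F\cong G\}.
\]
We assume throughout that $p$ is odd and that $G$ has order $p^m>1$. We write $d=\dim H^1(G,\Fp)$ and $r=\dim H^2(G,\Fp)$, and we let $c$ be the length of the lower $p$-central series of $G$.

Shafarevich \cite{Sha} showed that if $\cT_F\cong G$, then
\begin{equation}\label{shaf}
r-d\le \dim \mathcal O_F^\times/\mathcal O_F^{\times p}<[F:\Q].
\end{equation}
The resulting lower bound for $\tau_p(G)$ is at most quadratic in $m$, whereas the known upper bounds are exponential. Hajir, Maire and Ramakrishna \cite{HMR} obtained $\tau_p(G)\le p^{m+2}$. Kim \cite{Kim} recently obtained $\tau_p(G)\ll_p p^{\ell}m^2$, where $\ell$ is the length of the Frattini series of $G$, and showed that $\tau_p((\Z/p)^m)\asymp_p m^2$. The length $\ell$ can be as large as $m$.

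We show that \eqref{shaf} is the only restriction in large $p$-power degree. Theorem \ref{mainQ} provides a constant $C_p$ with the following property. If $n$ is a power of $p$ and $n\ge 3pd+3p^2c+C_p$, then
\[
G\cong\cT_F\ \text{ for some $F$ of degree $n$}\quad\Longleftrightarrow\quad r-d<n .
\]
Consequently
\[
r-d<\tau_p(G)\le p\cdot\max\{\,r-d,\ 3pd+3p^2c+C_p\,\}.
\]
This gives $\tau_p(G)\asymp_p r$ for every group with $c\le r$. For large $m$ it gives
\[
\binom m2<\max_{|G|=p^m}\tau_p(G)\le p\binom m2 .
\]
If $p\not\equiv\pm1\pmod 8$ or $p\not\equiv\pm1\pmod 9$, the maximum is asymptotic to $m^2/2$ (Theorem \ref{asymp}). These statements follow from Theorem \ref{main}, which treats extensions of degree $p$ of a base field with enough units. The prime $2$ is not covered.

The fields of \cite{HMR} and \cite{Kim} are built by a sequence of cyclic extensions of degree $p$, at least one for each layer of $G$. We use a single non-Galois extension of degree $p$, whose Galois closure has the affine group of $\Fp$ as Galois group. There are three steps. In Sections \ref{sec:exc} and \ref{sec:presc} we choose a large set of primes for which the relations of the tame Galois group are prescribed, except for commutators in which some prime appears twice. In Section \ref{sec:select} we show that this set contains a small subset, of size linear in $d$ and $c$, for which the full relations take whatever values we want in a given finite group. In Sections \ref{sec:wreath}--\ref{sec:main} we choose that group and those values so that the tower group is exactly $G$.

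Several of the tools come from earlier work. The exceptional set of Section \ref{sec:exc} is an equivariant form of the one used by Geyer and Jarden \cite{GJ}; see also \cite[\S4]{MU}. Adjusting the local behaviour of a solution of an embedding problem by auxiliary primes is the method of Scholz and Reichardt, in the cohomological form given by Neukirch \cite{Neu}. Discarding commutators with a repeated index is Milnor's device for link groups \cite{Mil}. Lemma \ref{grid} is a version for nilpotent groups of a combinatorial principle of Smith \cite{Sm}, which Demeio \cite{Dem} has applied to the Grunwald problem.

\section{Tame Presentations}

Subgroups of profinite groups are closed. We put $[a,b]=aba^{-1}b^{-1}$, and longer commutators are left-normed. The lower $p$-central series of a pro-$p$ group $H$ is given by $H_{(1)}=H$ and $H_{(i+1)}=H_{(i)}^p[H_{(i)},H]$. The Frattini subgroup is $\Phi(H)=H_{(2)}$.

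Through Section \ref{sec:main} we fix number fields $k\subset K$ such that
\begin{enumerate}
\item the class number of $k$ is prime to $p$;
\item $K/k$ is cyclic of degree $p-1$, all infinite places of $k$ split completely in $K$, and $\mu_p\not\subset K$.
\end{enumerate}
Let $u$ be the number of infinite places of $k$, and let $j=\dim\Cl(K)/p$. Put $\Delta=\Gal(K/k)$ and fix an isomorphism $\omega:\Delta\to\Fp^\times$. Every $\Fp[\Delta]$-module is a direct sum of the characters $\omega^i$, $0\le i\le p-2$. By (1), the trivial character does not occur in $\Cl(K)/p$ or in $\Cl(K)[p]$.

A \emph{$\Delta$-group} is a pro-$p$ group with an action of $\Delta$. We write $\ncl{\ \cdot\ }$ for the normal $\Delta$-stable subgroup generated by a set. If a $\Delta$-group $\fF$ is free as a pro-$p$ group, then equivariant homomorphisms from $\fF$ lift equivariantly along surjections of $\Delta$-groups. Indeed, $\fF\rtimes\Delta$ has $p$-cohomological dimension at most $1$, and complements are conjugate by the Schur--Zassenhaus theorem.

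\begin{defn}
A finite prime $v\nmid p$ of $k$ is \emph{admissible} if it splits completely in $K(\mu_p)$. The maximal pro-$p$ quotient of a decomposition group at $v$ is then generated by a Frobenius element $\sigma$ and a generator $\tau$ of inertia, with the single relator
\[
\rho_v(\sigma,\tau)=\sigma\tau\sigma^{-1}\tau^{-\mathrm Nv}.
\]
A \emph{local pair} at $v$ is such a pair $(\sigma,\tau)$, for some prime of $\bar k$ above $v$, or its image in a pro-$p$ quotient of the absolute Galois group $G_K$.
\end{defn}

Let $S$ be a finite set of admissible primes. Let $K_S$ be the maximal pro-$p$ extension of $K$ unramified outside the primes above $S$, and put $\cG_S=\Gal(K_S/K)$. A choice of complement gives $\Gal(K_S/k)=\cG_S\rtimes\Delta$. Put
\[
V=\{a\in K^\times:(a)\text{ is the $p$-th power of an ideal}\}/K^{\times p},
\]
and let $U_S\cong\Fp[\Delta]^{S}$ be the sum of the groups $\mathcal O_{\mathfrak q}^\times/\mathcal O_{\mathfrak q}^{\times p}$ over the primes $\mathfrak q$ of $K$ above $S$. Class field theory gives an exact sequence
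\begin{equation}\label{cft}
V\longrightarrow U_S\longrightarrow \cG_S/\Phi(\cG_S)\longrightarrow \Cl(K)/p\longrightarrow0 .
\end{equation}

\begin{lem}\label{koch}
Suppose that $V\to U_S$ is injective. Let $\pi:\fF\to\cG_S$ be an equivariant homomorphism from a free pro-$p$ group which is bijective on Frattini quotients. For each $v\in S$ let $(y_v,t_v)$ be any preimage of a local pair at $v$. Then $\ker\pi=\ncl{\rho_v(y_v,t_v):v\in S}$.
\end{lem}

\begin{proof}
By \cite[Theorem 11.3]{Koch}, the group of classes in $H^2(\cG_S,\Fp)$ that are locally trivial at all primes above $S$ embeds in the dual of $\ker(V\to U_S)$. It is therefore zero. Put $\mathfrak r=\ker\pi$. Transgression identifies $H^2(\cG_S,\Fp)$ with the dual of $\mathfrak r/\mathfrak r^p[\mathfrak r,\fF]$. By naturality it identifies the localizations at the primes above $v$ with the evaluations at the $\Delta$-conjugates of $\rho_v(y_v,t_v)$. Hence these conjugates span $\mathfrak r/\mathfrak r^p[\mathfrak r,\fF]$.
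\end{proof}

\section{An Exceptional Set}\label{sec:exc}

\begin{lem}\label{exc}
There is a set $T=T_0\sqcup T_1$ of admissible primes, with $|T_0|=j+1$ and $|T_1|=u-1$, such that $V\to U_T$ is injective and its image contains the summand $U_{T_1}$.
\end{lem}

\begin{proof}
The module $V$ is an extension of $\Cl(K)[p]$ by $\mathcal O_K^\times/\mathcal O_K^{\times p}$. By the unit theorem and (2), the latter is isomorphic to $\Fp[\Delta]^u/\Fp$. Thus
\[
V=\Fp[\Delta]^{u-1}\oplus V_0,\qquad V_0\cong\Fp[\Delta]/\Fp\oplus\Cl(K)[p],
\]
and $V_0$ embeds in $\Fp[\Delta]^{j+1}$.

A $\Delta$-map $V\to\Fp[\Delta]$ is determined by a linear form on $V$, its coefficient at $1$. By Kummer theory $\Gal(K(\mu_p,\sqrt[p]V)/K(\mu_p))=\Hom(V,\mu_p)$. So Chebotarev's theorem realizes any such map as $V\to U_{\{v\}}$ for infinitely many admissible $v$. Let $T_1$ realize the projection onto $\Fp[\Delta]^{u-1}$. Let $T_0$ realize the projection onto $V_0$ followed by its embedding.
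\end{proof}

Fix such a set $T$. Put $W=\cG_T/\Phi(\cG_T)$, and let $W_0\cong\Fp[\Delta]^{j+1}/V_0$ be the image of $U_T$ in $W$. By \eqref{cft}, the inertia groups above $T_1$ vanish in $W$ and those above $T_0$ span $W_0$. Moreover
\begin{equation}\label{W0}
W/W_0\cong\Cl(K)/p,\qquad \dim W_0=(p-2)j+1,\qquad \dim W_0^\Delta=j+1 .
\end{equation}

Choose a basis of $W$ consisting of eigenvectors and containing a basis of $W_0$. Let $\fF_0$ be the free pro-$p$ group on this basis, with $\Delta$ raising each generator to the Teichm\"uller lift of its character. Call $h_1,\dots,h_j$ the generators outside $W_0$, and $\chi_1,\dots,\chi_j$ their characters. Lift $\fF_0\to W$ to an equivariant surjection $\fF_0\to\cG_T$. For each $w\in T$ fix a preimage $(y_w^0,t_w^0)$ of a local pair at $w$. Note that $t_w^0\in\Phi(\fF_0)$ for $w\in T_1$.

\section{Prescribing the Relations}\label{sec:presc}

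Fix an integer $D\ge2$. For a finite set $X$, let $\fS_X$ be the free pro-$p$ group on the symbols $\delta s_\xi$ ($\delta\in\Delta$, $\xi\in X$), with the evident action of $\Delta$. Let $\fF_X$ be the free pro-$p$ product of $\fF_0$ and $\fS_X$. In $\fF_X$ put
\[
\fK_\xi=\ncl{s_\xi},\qquad \fN=(\fF_X)_{(D+1)}\prod_{\xi\in X}\Phi(\fK_\xi).
\]
Since $\fK_\xi\subset\fS_X\Phi(\fF_X)$, we have
\begin{equation}\label{Nsmall}
\fN\subset\Phi(\fS_X)\,(\fF_X)_{(3)} .
\end{equation}
The next result says that the relations of a tame Galois group are arbitrary modulo $\fN$.

\begin{prop}\label{presc}
For $w\in T$, let $y_w,t_w\in\fF_X$ be elements with images $y_w^0,t_w^0$ in $\fF_0=\fF_X/\ncl{\fS_X}$. For $\xi\in X$, let $y_\xi\in\fF_X$ be arbitrary. Then there exist
\begin{itemize}
\item distinct admissible primes $v_\xi\notin T$, outside any given finite set;
\item an equivariant map $\pi:\fF_X\to\cG_S$, bijective on Frattini quotients, where $S=T\cup\{v_\xi:\xi\in X\}$;
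\item elements $y_w'\in y_w\fN$, $t_w'\in t_w\fN$ and $y'_\xi\in y_\xi\fK_\xi\fN$,
\end{itemize}
such that $\pi$ maps $(y_w',t_w')$ to a local pair at $w$ and $(y'_\xi,s_\xi)$ to a local pair at $v_\xi$.
\end{prop}

\begin{proof}
Write $X=\{1,\dots,M\}$. In the finite group $Q=\fF_X/\fN$ put
\[
\mathfrak s=\ncl{\rho_w(y_w,t_w),\ [y_\xi,s_\xi]\ :\ w\in T,\ \xi\in X}.
\]
Let $H_i$ be the quotient of $Q/\mathfrak s$ by the images of $\fK_{i+1},\dots,\fK_M$. We construct by induction primes $v_1,\dots,v_i$ and a surjection $\psi_i:G_k\to H_i\rtimes\Delta$ lifting $G_k\to\Delta$, such that
\begin{itemize}
\item $\psi_i|_{G_K}$ is unramified outside $T\cup\{v_1,\dots,v_i\}$;
\item for $w\in T$, some local pair at $w$ is mapped to $(y_w,t_w)$;
\item for $\xi\le i$, some local pair at $v_\xi$ is mapped into $y_\xi\fK_\xi\times\{s_\xi\}$.
\end{itemize}
By Lemma \ref{koch} we have $H_0=\cG_T/(\cG_T)_{(D+1)}$, which gives $\psi_0$.

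Suppose that $\psi_{i-1}$ has been found, and let $L$ be the field it cuts out. The kernel $A$ of $H_i\to H_{i-1}$ is elementary abelian and is generated by $s_i$ as a $G_k$-module. Put $A'=\Hom(A,\mu_p)$. As $L/K$ is a $p$-extension, $\mu_p\not\subset L$. So the normal subgroup $\Gal(L(\mu_p)/L)$ of $\Gal(L(\mu_p)/k)$ has order prime to $p$ and no nonzero fixed vector in $A'$. Hence $H^1(\Gal(L(\mu_p)/k),A')=0$, and
\begin{equation}\label{inj}
H^1(k,A')\longrightarrow\Hom(G_{L(\mu_p)},A')\quad\text{is injective.}
\end{equation}

\emph{Step 1: a lift.} At every place we choose a local lift of $\psi_{i-1}$ to $H_i\rtimes\Delta$. At $w\in T$ we use $(y_w,t_w)$, which satisfies the local relation in $H_i$. At $v_\xi$ with $\xi<i$ we use any lift in $y_\xi\fK_\xi\times\{s_\xi\}$. It satisfies the local relation because $s_\xi^p=1$ and $s_\xi$ commutes with $y_\xi$ and $\fK_\xi$ in $H_i$. At any other place the image of inertia under $\psi_{i-1}$ has order prime to $p$. The local map then factors through a group of $p$-cohomological dimension at most $1$ whose inertia subgroup has order prime to $p$, and we take a lift factoring through that group.

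By \eqref{inj} and Chebotarev's theorem, $H^1(k,A')$ has no nonzero class that is everywhere locally trivial. By Poitou--Tate duality \cite[VIII, \S6]{NSW} neither has $H^2(k,A)$. So $\psi_{i-1}$ has a global lift $\psi'$.

Let $\Sigma$ be a finite set of places containing $T$, the primes $v_1,\dots,v_{i-1}$, the places above $p\infty$ and those where $\psi'$ ramifies. For $v\in\Sigma$, the chosen local lift differs from $\psi'$ by a class $a_v\in H^1(k_v,A)$. Let $\mathcal H\subset H^1(k,A')$ be the finite group of classes unramified outside $\Sigma$. Identify $\mu_p$ with $\frac1p\Z/\Z$ as an abstract group. The local Tate pairings give a homomorphism
\[
\kappa:\mathcal H\to\mu_p,\qquad \kappa(b)=-\sum_{v\in\Sigma}\langle a_v,b\rangle_v .
\]

\emph{Step 2: the new prime.} Choose $\sigma_0\in G_{K(\mu_p)}$ with $\psi_{i-1}(\sigma_0)=y_i$. Every $\sigma\in G_{L(\mu_p)}\sigma_0$ fixes $s_i\in A$ and $\mu_p$, so it defines a homomorphism $b\mapsto b(\sigma)(s_i)$ on $\mathcal H$.

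All of $\Hom(\mathcal H,\mu_p)$ arises in this way. Indeed, $b(\sigma_1\sigma_0)=b(\sigma_1)+b(\sigma_0)$ for $\sigma_1\in G_{L(\mu_p)}$. If $b(\sigma_1)(s_i)$ vanishes for all such $\sigma_1$, then the $G_k$-submodule $b(G_{L(\mu_p)})$ of $A'$ kills the generator $s_i$ of $A$. It is then zero, and $b=0$ by \eqref{inj}.

By Chebotarev's theorem there are thus infinitely many admissible primes $v_i\notin\Sigma$ with a Frobenius element $\sigma$ such that
\[
\psi_{i-1}(\sigma)=y_i,\qquad b(\sigma)(s_i)=\kappa(b)\quad(b\in\mathcal H).
\]
Evaluation at an inertia generator $\tau$ identifies $H^1(k_{v_i},A)/H^1_{\rm ur}(k_{v_i},A)$ with $A^{\sigma}$. Let $a_{v_i}$ correspond to $s_i$. For unramified $b$, the pairing $\langle a_{v_i},b\rangle_{v_i}$ is a fixed nonzero multiple of $b(\sigma)(s_i)$. We choose $\tau$ so that the multiple is $1$. Then
\[
\sum_{v\in\Sigma\cup\{v_i\}}\langle a_v,b\rangle_v=0\qquad(b\in\mathcal H).
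\]

By Poitou--Tate duality there is a class in $H^1(k,A)$, unramified outside $\Sigma\cup\{v_i\}$, which equals $a_v$ at each $v\in\Sigma$ and takes the value $s_i$ on $\tau$. Let $\psi_i$ be the twist of $\psi'$ by a cocycle in this class. It maps $(\sigma,\tau)$ into $y_i\fK_i\times\{s_i\}$, and it is surjective because $s_i$ generates $A$. At each $v\in\Sigma$ it is conjugate to the chosen local lift, and it equals that lift after a change of the prime above $v$. This completes the induction.

\emph{Step 3: the presentation.} The map $\psi_M$ factors through $\Gal(K_S/k)$. Choose the complement in this group so that it maps to $\Delta$. Define $\pi$ on $\fF_0$ as an equivariant lift of $\fF_0\to H_M=Q/\mathfrak s$, and send $s_\xi$ to the inertia generator of the local pair at $v_\xi$. The composite $\fF_X\to\cG_S\to Q/\mathfrak s$ is the natural map, which is bijective on Frattini quotients. Since $\cG_S$ needs at most $\dim W+(p-1)M$ generators, $\pi$ is also bijective on Frattini quotients.

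Take preimages $(y'_w,t'_w)$ and $(y'_\xi,s_\xi)$ of the local pairs. In $Q$ they satisfy the required conditions modulo $\mathfrak s$. Since $\mathrm Nv\equiv1\pmod p$ for $v\in S$, we get
\[
\rho_w(y_w',t_w')\equiv\rho_w(y_w,t_w),\qquad \rho_{v_\xi}(y'_\xi,s_\xi)\equiv[y_\xi,s_\xi]\pmod{\mathfrak s^p[\mathfrak s,Q]} .
\]
The left sides lie in the image of $\ker\pi$, which is a normal $\Delta$-stable subgroup of $Q$ contained in $\mathfrak s$. This image is therefore all of $\mathfrak s$. Multiplying the preimages by suitable elements of $\ker\pi$ finishes the proof.
\end{proof}

\section{Selecting Primes from a Grid}\label{sec:select}

Put $[N]=\{1,\dots,N\}$. Products over subsets $J\subset[N]$ are taken in a fixed order in which smaller sets come first. For $x\in\Omega^N$ we write $x_J\in\Omega^J$ for its projection.

\begin{lem}\label{grid}
Let $\Lambda=\Lambda_1\supset\dots\supset\Lambda_{N+1}=1$ be a central series of a finite group. For nonempty $J\subset[N]$ let $B_J$ be a subgroup of $\Lambda_{|J|}$. Suppose that for each $i$ the $B_J$ with $|J|=i$ generate $\Lambda_i/\Lambda_{i+1}$. Then there are a finite set $\Omega$ and maps $a_J:\Omega^J\to B_J$ such that, for every choice of maps $e_J:\Omega^J\to\Lambda_{|J|+1}$, the map
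\[
\Psi:\Omega^N\to\Lambda,\qquad \Psi(x)=\prod_{J\ne\emptyset}a_J(x_J)\cdot\prod_{J\neq\emptyset}e_J(x_J)
\]
is surjective.
\end{lem}

\begin{proof}
The box norm of $g:\Omega^J\to\mathbb C$ (see \cite{Gow}) is the number $\|g\|\ge0$ defined by
\[
\|g\|^{2^{|J|}}=\mathop{\mathbb E}_{x^0,x^1\in\Omega^J}\ \prod_{\epsilon\in\{0,1\}^J}\mathcal C^{|\epsilon|}g\big((x_i^{\epsilon_i})_{i\in J}\big),
\]
where $\mathcal C$ is complex conjugation. Repeated use of the Cauchy--Schwarz inequality gives $|\mathbb E\,gg'|\le\|g\|$ whenever $g'$ is a product of functions bounded by $1$, each independent of at least one variable.

Choose all values of all the $a_J$ uniformly and independently. Let $\chi$ be a character of $\Lambda_{|J|}/\Lambda_{|J|+1}$ that is nontrivial on $B_J$. In the average defining $\|\chi\circ a_J\|^{2^{|J|}}$, a term with $x_i^0\ne x_i^1$ for all $i$ has expected value zero. So the expected value of the average is at most $N/|\Omega|$. Given $\eta>0$, we may therefore fix $\Omega$ and the $a_J$ so that $\|\chi\circ a_J\|\le\eta$ for all such pairs $(J,\chi)$.

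Now let the $e_J$ and $\gamma\in\Lambda$ be given. Let $\vartheta_i$ be the proportion of $x$ with $\gamma^{-1}\Psi(x)\in\Lambda_{i+1}$, so that $\vartheta_0=1$. We have
\[
\gamma^{-1}\Psi(x)\equiv b(x)\prod_{|J|=i}a_J(x_J)\pmod{\Lambda_{i+1}},
\]
where $b(x)$ depends only on the tuple $z(x)=(a_J(x_J),e_J(x_J))_{|J|<i}$. This tuple takes at most $L=|\Lambda|^{2^{N+1}}$ values. By orthogonality of the characters $\chi$ of $\Lambda_i/\Lambda_{i+1}$,
\[
|\Lambda_i/\Lambda_{i+1}|\,\vartheta_i=\sum_\chi\ \mathop{\mathbb E}_x\ 1_{b(x)\in\Lambda_i}\,\chi(b(x))\prod_{|J|=i}\chi(a_J(x_J)).
\]
The trivial character contributes $\vartheta_{i-1}$.

For $\chi\ne1$, choose $J$ of size $i$ such that $\chi$ is nontrivial on $B_J$. Split the average according to the value of $z(x)$, and fix the variables outside $J$. The indicator function of a value of $z$ is a product of functions of fewer than $i$ variables, and every other set of size $i$ misses an element of $J$. So each of the at most $L$ pieces is bounded by $\eta$.

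Hence $\vartheta_i\ge\vartheta_{i-1}/|\Lambda_i/\Lambda_{i+1}|-L\eta$. It follows that $\vartheta_N\ge|\Lambda|^{-1}-NL\eta$, which is positive for small $\eta$.
\end{proof}

Let $\Gamma$ be a finite $\Delta$-group with $\Gamma_{(D+1)}=1$. Let $N>D$, and let $g_1,\dots,g_N\in\Gamma$ be elements of order $p$, any $N-D$ of which generate $\Gamma$. Given a finite set $\Omega$, put $X=[N]\times\Omega$. For $x\in\Omega^N$ define an equivariant map $f_x:\fF_X\to\Gamma$ by sending $s_{(i,x_i)}$ to $g_i$, and sending $\fF_0$ and all other $s_\xi$ to $1$.

\begin{prop}\label{select}
There are a finite set $\Omega$ and elements $\alpha_w\in\Phi(\fS_X)$ $(w\in T)$ and $y_\xi\in\fS_X$ $(\xi\in X)$ such that, for all choices of $\alpha'_w\in\alpha_w\fN$ and $y'_\xi\in y_\xi\fK_\xi\fN$, the map
\[
\Omega^N\to\Phi(\Gamma)^T\times\Gamma^N,\qquad x\mapsto\Big(\big(f_x(\alpha'_w)\big)_{w\in T},\ \big(f_x(y'_{(i,x_i)})\big)_{i\in[N]}\Big)
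\]
is surjective.
\end{prop}

\begin{proof}
\emph{Step 1: the elements.} Put $\Lambda_l=\Gamma_{(l)}^T\times\Gamma_{(l-1)}^N$ for $l\ge2$, and $\Lambda=\Lambda_1=\Lambda_2$. For $J\ne\emptyset$, let $C_J\subset\Gamma_{(|J|)}$ be generated by the commutators $[g_{i_1},\dots,g_{i_l}]$, where $(i_1,\dots,i_l)$ runs over the orderings of $J$. Put
\[
B_J=C_J^T\times\prod_{i\in J}C_{J\setminus\{i\}}\quad(|J|\ge2),\qquad B_J=1\quad(|J|=1),
\]
where $C_{J\setminus\{i\}}$ lies in the $i$-th factor of $\Gamma^N$.

Since $\Gamma$ is generated by elements of order $p$, its lower $p$-central series is its lower central series. For fixed $i$ and $l\le D$, the groups $C_J$ with $|J|=l$ and $i\notin J$ generate $\Gamma_{(l)}/\Gamma_{(l+1)}$. This follows by induction on $l$ from bilinearity of the commutator: if $|J'|=l-1$, then the $g_{i'}$ with $i'\notin J'\cup\{i\}$ generate $\Gamma$. So Lemma \ref{grid} applies and gives $\Omega$ and maps $a_J$.

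For $o\in\Omega^J$, write each component of $a_J(o)$ as a word in the generating commutators of $C_J$ or $C_{J\setminus\{i\}}$, and replace every letter $g_{i'}$ by $s_{(i',o_{i'})}$. Let $\alpha_w$ be the product, over all $J$ and all $o\in\Omega^J$, of the words coming from the $w$-components. Let $y_{(i,o')}$ be the product, over $J\ni i$ and $o\in\Omega^J$ with $o_i=o'$, of the words coming from the $i$-th components. A commutator is trivial when one of its letters is. Therefore
\[
\Big(\big(f_x(\alpha_w)\big)_w,\big(f_x(y_{(i,x_i)})\big)_i\Big)=\prod_J a_J(x_J).
\]

\emph{Step 2: the errors.} Say that a function $\Omega^N\to\Gamma$ has \emph{type} $(a,b)$ if it takes values in $\Gamma_{(a)}$ and depends on at most $b$ variables. Types add under commutators. Let $\mathcal E_l$ be the group generated by the functions of type $(a+1,a)$ with $a\ge l$. Then $\mathcal E_{l+1}$ is normal in $\mathcal E_l$ with abelian quotient, and $\mathcal E_D=1$. So every element of $\mathcal E_l$ has the form
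\begin{equation}\label{normalform}
x\mapsto\prod_{|J|\ge l}e_J(x_J),\qquad e_J:\Omega^J\to\Gamma_{(|J|+1)} .
\end{equation}

Let $\ev$ be the homomorphism sending $h\in\fF_X$ to the function $x\mapsto f_x(h)$. It sends each free generator to a function of type $(1,1)$, so its image normalizes $\mathcal E_1$. Let $\xi=(i,o')$. The group $\ev(\fK_\xi)$ is generated by the images of the commutators $[\delta s_\xi,b_1,\dots,b_a]$, where $a\ge0$ and the $b$'s are free generators. Such an image takes values in $\Gamma_{(a+1)}$, and it depends on $x_i$ and at most $a$ other variables. Two of them share the variable $x_i$, so their commutator has type $(a+a'+2,a+a'+1)$ and lies in $\mathcal E_1$. Also $\ev$ kills $(\delta s_\xi)^p$ and $(\fF_X)_{(D+1)}$. Hence $\ev(\fN)\subset\mathcal E_1$, and $\ev(\alpha_w^{-1}\alpha'_w)$ has the form \eqref{normalform} with $l=1$.

On the slice $x_i=o'$, the above generators of $\ev(\fK_\xi)$ have type $(a+1,a)$ in the remaining variables. So the restriction of $\ev(y_\xi^{-1}y'_\xi)$ to this slice has the form \eqref{normalform} in those variables, with $l=0$. Letting $o'$ vary, we obtain
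\[
f_x\big(y_{(i,x_i)}^{-1}y'_{(i,x_i)}\big)=\prod_{J\ni i}e_{J,i}(x_J),\qquad e_{J,i}:\Omega^J\to\Gamma_{(|J|)} .
\]
Together these functions form maps $e_J:\Omega^J\to\Lambda_{|J|+1}$. The map in the statement is then the map $\Psi$ of Lemma \ref{grid}.
\end{proof}

\section{A Wreath Product}\label{sec:wreath}

From now on put
\[
D=p(c+1),\qquad N=3(d+D+1).
\]
Write $G=\mathsf F/\mathsf R$, with $\mathsf F$ free pro-$p$ of rank $d$. Let $G^*=\mathsf F/\mathsf R^p[\mathsf R,\mathsf F]$ be the $p$-covering group of $G$. The kernel $Z$ of $G^*\to G$ is central, lies in $\Phi(G^*)$, and is an $\Fp$-vector space of dimension $r$. We have $G^*_{(c+2)}=1$. The subspace $Z'=Z\cap[G^*,G^*]$ has codimension at most $d$, since $Z/Z'$ embeds in $G^{*\rm ab}$.

Let $C=\langle\theta\rangle$ have order $p$. Let $\Aff=C\rtimes\Delta$ be the affine group of $\Fp$, acting by $\theta(a)=a+1$ and $\delta(a)=\omega(\delta)a$. It acts on the group $B$ of maps $\Fp\to G^*$ by $(gb)(a)=b(g^{-1}a)$. Put
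\[
B_0=\Big\{b\in B:\prod_a b(a)\in[G^*,G^*]\Big\},\qquad \Gamma=B_0\rtimes C .
\]
Then $\Gamma$ is a $\Delta$-group. The homomorphism $\pr:B\to G^*$, $b\mapsto b(0)$, is $\Delta$-invariant and maps $B_0$ onto $G^*$. Let $\tilde Z\subset B$ be the central subgroup of maps $\Fp\to Z$.

\begin{lem}\label{wreath}
\begin{enumerate}
\item[(a)] The space $B_0/\Phi(\Gamma)$ has dimension $d$, and $\Delta$ acts on it by $\omega$. Moreover $\tilde Z\cap B_0\subset\Phi(\Gamma)$.
\item[(b)] $\Gamma_{(D+1)}=1$.
\item[(c)] There are $g_1,\dots,g_N\in B_0\theta$ of order $p$, any $N-D$ of which generate $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The commutator of $(g,g^{-1},1,\dots)$ and $(h,1,h^{-1},\dots)$ is $([g,h],1,1,\dots)$. Hence $[B_0,B_0]=[B,B]$. So $B_0^{\rm ab}=\mathfrak a\otimes G^{*\rm ab}$, where $\mathfrak a$ is the augmentation ideal of $\Z[C]$. It follows that
\[
\Gamma^{\rm ab}=(\mathfrak a/\mathfrak a^2\otimes G^{*\rm ab})\times C .
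\]
As $\mathfrak a/\mathfrak a^2\cong C$, this group has exponent $p$. The map $b\mapsto\prod_a b(a)^a$ identifies $B_0/\Phi(\Gamma)$ with $G^*/\Phi(G^*)$. All assertions of (a) follow.

(b) Each of the $c+1$ quotients $B_{(i)}/B_{(i+1)}$ is centralized by $B$ and killed by $(\theta-1)^p$. Filtering them by the powers of $\theta-1$ gives a chain $B=B^1\supset\dots\supset B^{D+1}=1$ with $[B^i,B\rtimes C]\subset B^{i+1}$. We have $[\Gamma,\Gamma]\subset B_0\subset B^2$, so $\Gamma$ has nilpotency class at most $D$. Since $\Gamma^{\rm ab}$ has exponent $p$, this gives (b).

(c) The operator $1-\theta$ maps $B^{\rm ab}$ onto $B_0^{\rm ab}$. So every point of the affine space $B_0\theta/\Phi(\Gamma)$ is represented by a $B$-conjugate of $\theta$, which has order $p$. Choose $N$ points of this space at random. There are fewer than $p^{d+1}$ hyperplanes in $\Gamma/\Phi(\Gamma)$, and each contains at most a fraction $1/p$ of the affine space. The probability that some hyperplane contains $N-D$ of the points is therefore less than
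\[
p^{d+1}\,2^N\,p^{-(N-D)}=(8/p^2)^{d+D+1}<1.\qedhere
\]
\end{proof}

\section{Counting Generators}\label{sec:count}

In this section we assume $u\ge N+j+1$. We construct a family of fields $F_x$ of degree $p$ over $k$, and we bound the number of relations needed to reduce $\cT_{F_x}$ to $d$ generators.

Put $\fF=\fF_{[N]}$ and $\fS=\fS_{[N]}$. Let $f:\fF\to\Gamma$ be the equivariant surjection that kills $\fF_0$ and sends $s_i$ to $g_i$. Let $W_1$ be the kernel of the map $\fS/\Phi(\fS)=\Fp[\Delta]^N\to\Gamma/\Phi(\Gamma)$. Then
\begin{equation}\label{W1}
\dim W_1=(p-1)N-d-1 .
\end{equation}
The module $W_1$ is the image of $\fS\cap\ker f$, and it can be generated by $N$ elements.

Choose a subset $T_1'\subset T_1$ of size $N$, and $j$ further primes $w_1,\dots,w_j\in T_1$. Define elements $\beta_w\in\ker f$ as follows.
\begin{itemize}
\item For $w\in T_1'$, take $\beta_w\in\fS\cap\ker f$ whose classes generate the module $W_1$.
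\item For $1\le l\le j$, put $\beta_{w_l}=[s_1,h_l]$.
\item For all other $w\in T$, put $\beta_w=1$.
\end{itemize}

Let $\Omega$, $X$, $\alpha_w$ and $y_\xi$ be given by Proposition \ref{select}. Define equivariant maps $\iota:\fF\to\fF_X$ and $q_x:\fF_X\to\fF$ (for $x\in\Omega^N$) which are the identity on $\fF_0$ and satisfy
\[
\iota(s_i)=\prod_{o\in\Omega}s_{(i,o)},\qquad q_x(s_{(i,o)})=\begin{cases}s_i&\text{if }o=x_i,\\1&\text{otherwise.}\end{cases}
\]
Then $q_x\iota$ is the identity and $fq_x=f_x$. Apply Proposition \ref{presc} to the elements $y_\xi$ and
\[
y_w=y_w^0,\qquad t_w=t_w^0\,\iota(\beta_w)\,\alpha_w .
\]
We obtain primes $v_\xi$, elements $y'_\xi$, and elements $t'_w=t^0_w\iota(\beta_w)\alpha'_w$ with $\alpha_w'\in\alpha_w\fN$. For $x\in\Omega^N$ define elements of $\fF$ by
\[
R_w(x)=q_x(t'_w)=t_w^0\,\beta_w\,q_x(\alpha'_w),\qquad R_i(x)=[s_i,q_x(y'_{(i,x_i)})].
\]
Their images in $\Gamma$ are
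\begin{equation}\label{values}
f(R_w(x))=f_x(\alpha'_w),\qquad f(R_i(x))=[g_i,f_x(y'_{(i,x_i)})].
\end{equation}
Finally put
\[
\fU=f^{-1}(B_0),\qquad \fO=\ncl{s_1^p,\dots,s_N^p},\qquad \fR_x=\fO\cdot\ncl{R_w(x),R_i(x):w\in T,\ i\in[N]}.
\]
Then $\fR_x\subset\fU$ and $(\fF\rtimes\Delta)/\fU=\Aff$. Let $U$ be the maximal pro-$p$ quotient of $(\fU/\fO)\rtimes\Delta$. It is a quotient of $\fU$, and $\pr\circ f$ induces a surjection $\varphi:U\to G^*$.

\begin{lem}\label{field}
For each $x\in\Omega^N$ there is an extension $F_x/k$ of degree $p$ such that $\cT_{F_x}$ is the quotient of $U$ by the image of $\fR_x$. It is totally ramified at the primes $v_{(i,x_i)}$, and all infinite places split completely in it.
\end{lem}

\begin{proof}
Let $L$ be the maximal pro-$p$ extension of $K$ that is unramified outside the primes $v_{(i,x_i)}$ and has ramification indices at most $p$. Its Galois group is obtained from $\cG_S$ by killing inertia at the other primes of $S$ and $p$-th powers of inertia at the $v_{(i,x_i)}$. By Lemma \ref{koch}, $\Gal(L/k)=(\fF/\fR_x)\rtimes\Delta$.

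Let $E$ and $F_x$ be the fixed fields of $\fU$ and $\fU\rtimes\Delta$. The cyclic extension $E/K$ has degree $p$ and is ramified at every prime above the $v_{(i,x_i)}$. Hence $L$ is the maximal unramified pro-$p$ extension of $E$. It contains every unramified $p$-extension of $F_x$, and the inertia groups of $L/F_x$ have order prime to $p$. So $\cT_{F_x}$ is the maximal pro-$p$ quotient of $\Gal(L/F_x)$. The assertions about places follow from the corresponding ones for $E/K$ and from (2).
\end{proof}

Consider the $\Fp[\Aff]$-module $Y=\fU/\Phi(\fU)\fO$. Its space of coinvariants $Y_\Delta$ is $U/\Phi(U)$. Let $\cM$ be the free $\Fp[\Aff]$-module with basis $e_w$ ($w\in T$) and $e_i$ ($i\in[N]$). Sending $e_w$ to $R_w(x)$ and $e_i$ to $R_i(x)$ defines a surjection
\begin{equation}\label{relmod}
\cM\longrightarrow\fR_x/\fO\,\fR_x^p[\fR_x,\fU].
\end{equation}
Let $\lambda_x:\cM\to Y$ be the induced map.

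\begin{lem}\label{pivot}
There is a subspace $\cP\subset\cM_\Delta$ of dimension $pj+(p-1)N-d+1$ such that $\dim Y_\Delta/\lambda_x(\cP)\le d$ for every $x\in\Omega^N$.
\end{lem}

\begin{proof}
Put $\varepsilon=\theta-1$ and $\nu=\varepsilon^{p-1}=1+\theta+\dots+\theta^{p-1}$ in $\Fp[C]$. For an $\Fp[\Aff]$-module $A$ put $\gr^iA=\varepsilon^iA/\varepsilon^{i+1}A$. This is zero for $i\ge p$. Multiplication by $\varepsilon$ is a $\Delta$-equivariant surjection $\gr^iA\otimes\omega\to\gr^{i+1}A$.

\emph{Step 1: the module $Y$.} We have $\fF/\Phi(\fU)\fO=Y\rtimes\langle s_1\rangle$, where $s_1$ has order $p$ and acts as $\theta$. The second and third terms of the lower $p$-central series of this group are $\varepsilon Y$ and $\varepsilon^2Y$. Hence
\[
\gr^0Y=\fU/\Phi(\fF)=W\oplus\ker(\Fp[\Delta]^N\to C).
\]
Let $Y'\subset Y$ be the image of $\fS\cap\fU$. It is a submodule which maps onto the second summand, and the image of $\Phi(\fS)$ is $\varepsilon Y'$. As a $C$-module, $Y'$ is generated by those elements $y=(\delta s_i)^as_1^{-1}$ that lie in $\fU$. For these, $\nu y=(ys_1)^p$ is trivial. So $\nu Y'=0$.

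\emph{Step 2: the relations.} By \eqref{Nsmall}, the image of $q_x(\alpha'_w)$ lies in $\varepsilon Y'+\varepsilon^2Y$. In particular the class of $\lambda_x(e_w)$ in $\gr^0Y$ is that of $t^0_w\beta_w$, which does not depend on $x$. The $\Delta$-span of the $e_w$ with $w\in T_0$ maps onto $W_0$, and the $\Delta$-span of the $e_w$ with $w\in T_1'$ maps onto $W_1$. Choose $\Delta$-submodules $P_0$ and $P_1$ of these spans that map isomorphically onto $W_0$ and $W_1$.

Since $t^0_{w_l}\in\Phi(\fF_0)\subset\Phi(\fU)$, we have $\lambda_x(e_{w_l})\in\varepsilon h_l+\varepsilon Y'+\varepsilon^2Y$. The group $\Delta$ acts on the class of $\varepsilon h_l$ in $\gr^1Y$ by $\chi_l\omega$. So the $\chi_l\omega$-eigencomponent $e_l'$ of $e_{w_l}$ also satisfies
\begin{equation}\label{junk}
\lambda_x(e'_l)\in\varepsilon h_l+\varepsilon Y'+\varepsilon^2Y .
\end{equation}
Let $P_2$ be the span of $e_1',\dots,e'_j$. Let $P=\Fp[C]\otimes(P_0\oplus P_1\oplus P_2)$ be the submodule of $\cM$ generated by the three spaces.

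\emph{Step 3: the quotient.} Put $\bar Y=Y/\lambda_x(P)$. Then
\[
\gr^0\bar Y=\Cl(K)/p\ \oplus\ B_0/\Phi(\Gamma),
\]
which has no nonzero $\Delta$-invariants by (1) and Lemma \ref{wreath}(a). The first summand is spanned by the $h_l$, and the second is the image of $Y'$. By \eqref{junk}, $\varepsilon$ maps the second summand onto $\gr^1\bar Y$. So $\dim\gr^1\bar Y\le d$, and
\[
\dim\bar Y_\Delta=\sum_{i=1}^{p-1}\dim(\gr^i\bar Y)^\Delta\le\sum_{i=0}^{p-2}\dim(\gr^1\bar Y\otimes\omega^i)^\Delta=\dim\gr^1\bar Y\le d .
\]

We have $\lambda_x(P_1\oplus P_2)\subset Y'+\varepsilon Y$, so $\lambda_x$ kills $\nu(P_1\oplus P_2)$. Let $\cP$ be a complement in $P_\Delta$ to the image of $\nu(P_1\oplus P_2)$. Then $Y_\Delta/\lambda_x(\cP)=\bar Y_\Delta$. The graded pieces of $P/\nu(P_1\oplus P_2)$ consist of $P_0\otimes\omega^i$ for $0\le i\le p-1$ and $(P_1\oplus P_2)\otimes\omega^i$ for $0\le i\le p-2$. By \eqref{W0} and \eqref{W1},
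\[
\dim\cP=\dim W_0+\dim W_0^\Delta+\dim W_1+j=pj+(p-1)N-d+1.\qedhere
\]
\end{proof}

\section{Extensions of Degree $p$}\label{sec:main}

\begin{thm}\label{main}
Let $p$ be an odd prime and $k$ a number field with $u$ infinite places and class number prime to $p$. Let $K/k$ be cyclic of degree $p-1$, completely split at infinity, with $\mu_p\not\subset K$, and put $j=\dim\Cl(K)/p$. Let $G$ be a nontrivial finite $p$-group with $d$ generators, $r$ relations and $p$-class $c$, and suppose that
\[
u\ge3d+3p(c+1)+j+4 .
\]
Then $G\cong\cT_F$ for some extension $F/k$ of degree $p$ if and only if $r-d<pu$. In that case there are infinitely many such $F$ in which all infinite places of $k$ split completely.
\end{thm}

\begin{proof}
An extension of $k$ of degree $p$ does not contain $\mu_p$ and has unit rank less than $pu$. So the condition is necessary by \eqref{shaf}. Now assume $r-d<pu$. The hypothesis on $u$ says that $u\ge N+j+1$, so Section \ref{sec:count} applies.

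\emph{Step 1: values for the relations.} The space $\cM_\Delta$ has dimension $p(u+j+N)$, with basis the elements $\theta^ae_w$ and $\theta^ae_i$. Let $\mathcal A$ be its quotient by $\cP$ and the $N$ elements $\nu e_i$. By Lemma \ref{pivot},
\[
\dim\mathcal A\ge p(u+j)+(p-1)N-\dim\cP=pu+d-1\ge r .
\]
The $u+j+N$ elements $\nu e_w$ and $\varepsilon^{p-2}e_i$ span a subspace of $\mathcal A$ of codimension at least $d$, because $u+j+N\le pu-1$. Enlarge it to a subspace of codimension exactly $\dim Z/Z'$. Map that subspace onto $Z'$, and map a complement of it onto a complement of $Z'$. This gives a linear surjection $\mu_0:\cM_\Delta\to Z$ with
\[
\mu_0(\cP)=0,\qquad\mu_0(\nu e_i)=0,\qquad\mu_0(\nu e_w)\in Z',\qquad\mu_0(\varepsilon^{p-2}e_i)\in Z' .
\]

By Frobenius reciprocity there is an $\Aff$-map $\mu:\cM\to\tilde Z$ with $\pr\circ\mu=\mu_0$. An element $z\in\tilde Z$ lies in $B_0$ if and only if $\pr(\nu z)\in Z'$. So $z_w=\mu(e_w)$ lies in $\tilde Z\cap B_0$, and hence in $\Phi(\Gamma)$ by Lemma \ref{wreath}(a). Next, the constant function $\nu\mu(e_i)$ is zero. As $\tilde Z$ is free over $\Fp[C]$, we can write $\mu(e_i)=\varepsilon z_i$ with $z_i\in\tilde Z$. Then $\pr(\nu z_i)=\mu_0(\varepsilon^{p-2}e_i)\in Z'$, so $z_i\in B_0$.

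\emph{Step 2: the field.} By Proposition \ref{select} there is an $x\in\Omega^N$ such that
\[
f_x(\alpha_w')=z_w\quad(w\in T),\qquad f_x(y'_{(i,x_i)})=z_i\quad(i\in[N]).
\]
By \eqref{values}, $f(R_w(x))=\mu(e_w)$ and $f(R_i(x))=\varepsilon z_i=\mu(e_i)$. Thus $f(\fR_x)\subset\tilde Z$. Since $\tilde Z$ is central in $B$ and has exponent $p$, the map $f$ is defined on the target of \eqref{relmod}, and its composite with \eqref{relmod} is $\mu$. In particular $\varphi(\fR_x)=Z$. Put $F=F_x$.

\emph{Step 3: the tower group.} Lift a basis of $\cP$ to $\cM$, and represent the images under \eqref{relmod} by elements of $\fR_x$. Let $U_1$ be the quotient of $U$ by the normal subgroup these elements generate. By Lemma \ref{pivot}, $U_1$ needs at most $d$ generators. Since $\mu_0(\cP)=0$, the surjection $\varphi$ factors through $U_1$, and $U_1\to G^*$ is bijective on Frattini quotients. So the natural map $\mathsf F\to G^*$ lifts to a surjection $\mathsf F\to U_1$.

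By Lemma \ref{field}, $\cT_F$ is the quotient of $U_1$ by the image of $\fR_x$. Let $\mathsf R'$ be the kernel of $\mathsf F\to\cT_F$. Its image in $G^*$ is $\varphi(\fR_x)=Z$, that is, $\mathsf R'\mathsf R^p[\mathsf R,\mathsf F]=\mathsf R$. Hence $\mathsf R'=\mathsf R$ and $\cT_F\cong G$.

The primes $v_{(i,x_i)}$ ramify in $F$ and can be taken outside any finite set. So there are infinitely many such fields.
\end{proof}

\begin{rem}
A chain of ramified cyclic extensions of degree $p$ could not give a result of this kind. Suppose that $F/F'$ is such an extension and that the $p$-class group of $F$ is cyclic of order $p^e$. The norm element of $\Gal(F/F')$ acts on it as multiplication by $p$. So the $p$-class group of $F'$, which is a quotient of it, is cyclic of order at least $p^{e-1}$. A chain starting from $\Q$ therefore needs degree at least $p^e$ to reach $G=\Z/p^e$.
\end{rem}

\section{Degree Bounds over $\Q$}

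\begin{lem}\label{base}
Let $k_0$ be a real abelian field with class number prime to $p$ in which $p$ is inert. There is a constant $C(p,k_0)$ with the following property. If $n=p^b[k_0:\Q]$ with $b\ge1$, and if
\[
n\ge3pd+3p^2c+C(p,k_0)\qquad\text{and}\qquad n>r-d,
\]
then $G\cong\cT_F$ for infinitely many totally real fields $F$ of degree $n$.
\end{lem}

\begin{proof}
Let $k$ be the layer of degree $p^{b-1}$ of the cyclotomic $\Z_p$-extension of $k_0$. At most one prime ramifies in $k/k_0$, so the class number of $k$ is prime to $p$ by Iwasawa's theorem \cite[Theorem 10.4]{Wa}.

Fix a prime $\ell\equiv1\pmod{2(p-1)}$ that is unramified in $k_0$. Let $K_0$ be the subfield of $\Q(\mu_\ell)$ of degree $p-1$, which is real. Then $K=kK_0$ is totally real and cyclic of degree $p-1$ over $k$. It is a layer of the cyclotomic $\Z_p$-extension of the abelian field $k_0K_0$. By the theorem of Ferrero and Washington \cite{FW}, the $\mu$-invariant of that extension vanishes. So $j=\dim\Cl(K)/p$ is at most some $j_0$ independent of $b$ \cite[Proposition 13.23]{Wa}.

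Now apply Theorem \ref{main} with $u=n/p$, taking $C(p,k_0)=3p^2+pj_0+4p$.
\end{proof}

\begin{thm}\label{mainQ}
For every odd prime $p$ there is a constant $C_p$ with the following property. Let $G$ be a nontrivial finite $p$-group with $d$ generators, $r$ relations and $p$-class $c$. Let $n\ge3pd+3p^2c+C_p$ be a power of $p$. Then the following are equivalent:
\begin{enumerate}
\item[(i)] $r-d<n$;
\item[(ii)] $G\cong\cT_F$ for some number field $F$ of degree $n$;
\item[(iii)] $G\cong\cT_F$ for infinitely many totally real fields $F$ of degree $n$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine \eqref{shaf} with Lemma \ref{base} for $k_0=\Q$.
\end{proof}

\begin{cor}\label{tau}
For every nontrivial finite $p$-group $G$,
\[
r-d<\tau_p(G)\le p\cdot\max\{\,r-d,\ 3pd+3p^2c+C_p\,\}.
\]
For all sufficiently large $m$,
\[
\binom m2<\max_{|G|=p^m}\tau_p(G)\le p\binom m2 .
\]
\end{cor}

\begin{proof}
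For the first upper bound, take $n$ to be the least power of $p$ exceeding the maximum. If $|G|=p^m$, then $d+c\le m+1$. The number $r-d$ is the rank of the Schur multiplier $H_2(G,\Z)$, which has order at most $p^{\binom m2}$ by Green's theorem \cite{Gr}. So $r-d\le\binom m2$, with equality for $G=(\Z/p)^m$.
\end{proof}

For most primes the factor $p$ can be removed.

\begin{thm}\label{asymp}
Suppose that $p\not\equiv\pm1\pmod8$ or $p\not\equiv\pm1\pmod9$. For every $\eta>0$ there is a constant $C_{p,\eta}$ such that
\[
\tau_p(G)\le(1+\eta)\max\{\,r-d,\ 3pd+3p^2c+C_{p,\eta}\,\}
\]
for all $G$. In particular $\tau_p(G)\sim r$ as $c/r\to0$, and
\[
\max_{|G|=p^m}\tau_p(G)\sim m^2/2\qquad(m\to\infty).
\]
\end{thm}

\begin{proof}
Take $q=2$ if $p\not\equiv\pm1\pmod 8$, and $q=3$ otherwise. Then $q\ne p$ and $p\not\equiv\pm1\pmod{2q^2}$, so $p$ is inert in the $\Z_q$-extension of $\Q$. Horie \cite{Ho} proved that under this congruence condition $p$ does not divide the class number of $\Q(\mu_{q^a})$ for any $a$. These fields are totally ramified at $q$, so the same holds for their subfields. Hence Lemma \ref{base} applies to each layer $k_0$ of the $\Z_q$-extension.

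Since $\log q/\log p$ is irrational, there is an $a_0$ such that, for all large $t$, the interval $(t,(1+\eta)t]$ contains a number $q^ap^b$ with $0\le a\le a_0$ and $b\ge1$. Only finitely many fields $k_0$ are involved, and the inequality follows.

The first asymptotic statement now follows from \eqref{shaf} and the Golod--Shafarevich inequality $r>d^2/4$ \cite[III, \S9]{NSW}. The second follows as in Corollary \ref{tau}.
\end{proof}

\begin{rem}
We do not know whether the term involving $c$ is needed, so the size of $\tau_p(G)$ remains undetermined when $c$ is much larger than $r$. The case $p=2$ also remains open. There \eqref{inj} can fail, and reciprocity laws restrict the relations that can be prescribed in Proposition \ref{presc}.
\end{rem}

\end{document}
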